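\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\D}{\mathsf{D}_4}
\newcommand{\gAut}{\mathbf{Aut}}
\newcommand{\gSL}{\mathbf{SL}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\gmu}{\boldsymbol{\mu}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{examples}[theorem]{Examples}

\title{Triality and the Rost invariant of groups of type $^3\mathsf{D}_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G15, 11E72, 17A75, 17C40}
\keywords{Algebraic group of type $^3\mathsf{D}_4$, triality, Rost
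invariant, cyclic composition, symmetric composition, Albert algebra.}

\begin{document}
\begin{abstract}
We prove that, over any field, simply connected groups of type $^3\D$
with trivial Tits class are classified by their cubic field and their
Rost invariant. We deduce a cohomological classification of their outer
automorphisms of order~$3$: the conjugacy classes correspond to the
symmetric compositions with two prescribed invariants. If the base field
contains a root of $X^2+X+1$, such automorphisms exist exactly when the
Rost invariant does not have order~$6$. It also follows that, in
characteristic different from $2$ and $3$, Albert algebras are classified
up to isotopy by their invariants $f_3$ and $g_3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be an adjoint or simply connected simple group of type $\D$ over
a field $F$. The Galois action on the three outer vertices of its Dynkin
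diagram defines a cubic \'etale $F$-algebra $L$, and the automorphisms of
$G$ over $F$ fit in an exact sequence
\[
1\longrightarrow G^{\ad}(F)\longrightarrow\Aut(G)
\stackrel{\pi}{\longrightarrow}\Aut_F(L).
\]
Outer automorphisms of order~$3$ are called \emph{trialitarian}. When $L$
is split, they were classified in \cite{CKT} and \cite{CEKT}. We consider
the type $^3\D$, where $L$ is a cyclic field extension of $F$. Garibaldi
and Petersson \cite{GP} showed that $\pi$ is then onto if and only if the
Tits class of $G$ is trivial, which means that $G$ comes from a cyclic
composition $\Gamma$. In characteristic different from~$2$, Knus and
Tignol \cite{KT} proved that $G$ has a trialitarian automorphism if and
only if $\Gamma$ is induced by a symmetric composition, and that the
conjugacy classes correspond to the symmetric compositions that induce
$\Gamma$; see also the appendix of \cite{QMT}. These results do not tell
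which symmetric compositions, if any, induce a given $\Gamma$. Two
cohomological invariants $f_3$ and $g_3$, the $2$-primary and $3$-primary
parts of the Rost invariant, are used in \cite[Remark~2.1]{KT} to give
necessary conditions. In this paper we show that these invariants settle
the question, and we remove the restriction on the characteristic.

Our main tool is a classification theorem: two cyclic compositions with
the same cubic field are isotopic if and only if they have the same
invariants $f_3$ and $g_3$ (Theorem~\ref{th:class}). We deduce in
Theorem~\ref{th:main} that the conjugacy classes of trialitarian
automorphisms above a generator $\rho$ of $\Gal(L/F)$ correspond to the
symmetric compositions $\Sigma$, with norm $n$, such that
\[
[n]=f_3(G)\qquad\text{and}\qquad
g_3\bigl(\Sigma\otimes(L,\rho)\bigr)=g_3(G).
\]
If $X^2+X+1$ has a root in $F$, trialitarian automorphisms exist if and
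only if $f_3(G)=0$ or $g_3(G)=0$ (Corollary~\ref{cor:exist}). If moreover
the characteristic is not $2$ or $3$, their conjugacy classes are
described by an equation in the Brauer class of an algebra of degree~$3$
(Corollary~\ref{cor:explicit}).

The classification also bears on Serre's question \cite{Serre} whether
Albert algebras are determined by their invariants $f_3$, $f_5$, $g_3$,
which is recorded as open in \cite[\S3]{PT}. Positive answers for
algebras built on the same associative algebra were given in \cite{PST}
and, up to isotopy, in \cite{Th99}. Rost \cite{Rost} showed that Albert
algebras with the same invariants become isomorphic over an extension of
degree prime to~$3$. We prove in Corollary~\ref{cor:albert} that $f_3$
and $g_3$ determine an Albert algebra up to isotopy over the base field,
and that $g_3$ determines a first Tits construction up to isomorphism. We
do not decide whether isotopic Albert algebras with the same $f_5$ are
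always isomorphic.

Cyclic compositions and their invariants are reviewed in
\S\ref{sec:cyc}. The classification is proved in \S\ref{sec:class}. Its
main new step is a descent along extensions of degree prime to~$3$
(Lemma~\ref{lem:descent}), modeled on Springer's proof \cite{Springer}
that anisotropic quadratic forms stay anisotropic in odd degree. The
extension from which the descent starts is supplied by a result of
Garibaldi, Petrov and Semenov \cite{GPS} on groups of type
$\mathsf{E}_6$. The applications to groups are in \S\ref{sec:groups}.

Unexplained notation follows \cite{BoI}. The characteristic of $F$ is
arbitrary unless we say otherwise. We write $F_s$ and $\Fb$ for separable
and algebraic closures of $F$, and $\omega\in\Fb$ for a root of
$X^2+X+1$; thus $\omega=1$ in characteristic~$3$.

\section{Cyclic compositions and their invariants}
\label{sec:cyc}

Fix a cyclic cubic field extension $L/F$ and a generator $\rho$ of its
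Galois group, and put $\ell^\#=\rho(\ell)\rho^2(\ell)$ for $\ell\in L$. A
\emph{cyclic composition} over $(L,\rho)$ is a triple $\Gamma=(V,Q,*)$,
where $(V,Q)$ is an $8$-dimensional quadratic space over $L$ with
nondegenerate polar form $b$, and $*$ is an $F$-bilinear product on $V$
such that
\begin{gather*}
(\lambda x)*(\mu y)=\rho(\lambda)\rho^2(\mu)(x*y),\\
Q(x*y)=\rho\bigl(Q(x)\bigr)\rho^2\bigl(Q(y)\bigr),\qquad
b(x*y,z)=\rho\bigl(b(y*z,x)\bigr)
\end{gather*}
for $x,y,z\in V$ and $\lambda,\mu\in L$; see \cite[Ch.~4]{SpV},
\cite[\S36.B]{BoI}. For $x\in V$ we set
\[
x^2=x*x,\qquad N(x)=b(x^2,x),\qquad
\Delta(x)=N(x)^2-4N_{L/F}\bigl(Q(x)\bigr).
\]
The forms $N$ and $\Delta$ take their values in $F$, and
$N(\ell x)=N_{L/F}(\ell)N(x)$. The Gram determinant of $x,x^2$ is
$-\Delta(x)$. From the identities $x*(y*x)=\rho(Q(x))y$ and
$(x*y)*x=\rho^2(Q(x))y$ and their linearizations one gets
\begin{equation}\label{eq:rank2}
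x*x^2=\rho\bigl(Q(x)\bigr)x,\quad x^2*x=\rho^2\bigl(Q(x)\bigr)x,\quad
x^2*x^2=N(x)x-Q(x)x^2.
\end{equation}
Hence $Lx+Lx^2$ is closed under $*$.

Let $\Gamma'=(V',Q',*')$ be a second cyclic composition over $(L,\rho)$,
with forms $N'$ and $\Delta'$, and let $\nu\in\Gal(L/F)$. A
\emph{$\nu$-semilinear isotopy} with \emph{multiplier} $\mu\in L^\times$
is a $\nu$-semilinear bijection $f\colon V\to V'$ such that
\[
Q'\bigl(f(x)\bigr)=\mu^\#\nu\bigl(Q(x)\bigr)\quad\text{and}\quad
f(x)*'f(y)=\mu f(x*y).
\]
It multiplies $N$ by $N_{L/F}(\mu)$ and $\Delta$ by $N_{L/F}(\mu)^2$. We
call $\Gamma$ and $\Gamma'$ \emph{isotopic} if there is an $L$-linear
isotopy between them, and \emph{isomorphic} if there is one with
multiplier~$1$. For instance, $\Gamma$ is isotopic to
$\Gamma^\lambda=(V,\lambda^\#Q,\lambda*)$ for every $\lambda\in L^\times$.

A \emph{symmetric composition} $\Sigma=(S,n,\star)$ is a nondegenerate
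$8$-dimensional quadratic space over $F$ with a bilinear product
satisfying $n(x\star y)=n(x)n(y)$ and
$b_n(x\star y,z)=b_n(x,y\star z)$. Its norm $n$ is a $3$-fold Pfister
form. It is either an Okubo composition or the para-Cayley composition
$\widetilde C$ of a Cayley algebra $C$, with product
$x\star y=\overline x\,\overline y$. If $\omega\in F$, the norm of every
Okubo composition is hyperbolic. (See \cite[\S34]{BoI}, and \cite{El97}
for characteristic~$3$.) The \emph{induced} cyclic composition
$\Sigma\otimes(L,\rho)$ is $S\otimes_FL$ with the form $n_L$ and the
product $x*y=\widehat\rho(x)\star\widehat\rho^{\,2}(y)$, where
$\widehat\rho=\Id_S\otimes\rho$. The map $\widehat\rho$ is a
$\rho$-semilinear isotopy with multiplier~$1$.

Let $C_0$ be the split Cayley algebra and
$\Gamma_0=\widetilde C_0\otimes(L,\rho)$. Over $F_s$ every cyclic
composition is isomorphic to $\Gamma_0$, and takes the form
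\begin{equation}\label{eq:split}
V=V_1\oplus V_2\oplus V_3,\quad V_i=C_0,\quad Q(x)_i=n(x_i),\quad
(x*y)_i=x_{i+1}\star y_{i+2}.
\end{equation}
Here indices are read modulo~$3$, and $V_i=e_iV$ for the primitive
idempotents $e_1,e_2,e_3$ of $L\otimes F_s$. The automorphism group scheme
of \eqref{eq:split} is $\mathbf{Spin}(n)$, acting by its three
$8$-dimensional representations. Over $\Fb$ it is transitive on the pairs
$(x_1,x_2)$ with $n(x_1)=n(x_2)=1$, and the stabilizer of $(1,1)$ is
$\gAut(C_0)$. For these facts see \cite[\S\S35, 36]{BoI}, and \cite{BT},
\cite[\S\S3, 4]{AG} in arbitrary characteristic. Thus $\gAut_L(\Gamma)$
is simply connected of type $^3\D$. The group $G_0=\gAut_L(\Gamma_0)$ is
quasi-split, and $H^1(F,G_0)$ is the set of isomorphism classes of cyclic
compositions over $(L,\rho)$.

The first lemma is known in characteristic different from~$2$; see
\cite[(44.16)]{BoI} and \cite[\S3]{KT}.

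\begin{lemma}\label{lem:isot}
\begin{enumerate}
\item[(i)] Two cyclic compositions are isotopic if and only if their
classes have the same image in $H^1(F,G_0^{\ad})$.
\item[(ii)] Every $F$-isomorphism $\gAut_L(\Gamma)\to\gAut_L(\Gamma')$ is
conjugation $\Int(f)$ by a semilinear isotopy
$f\colon\Gamma\to\Gamma'$, which is unique up to a factor in $L^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the group scheme of $L$-linear isotopies of $\Gamma_0$. The
multiplier is a homomorphism $I\to R_{L/F}\Gm$ with kernel $G_0$. On
homotheties it is the isogeny $\ell\mapsto\ell^\#\ell^{-1}$, whose kernel
is the center of $G_0$. So there is a central extension
\[
1\to R_{L/F}\Gm\to I\to G_0^{\ad}\to1.
\]
By Hilbert's Theorem~90 the map $H^1(F,I)\to H^1(F,G_0^{\ad})$ is
injective, which proves (i).

An isomorphism as in (ii) permutes the outer vertices of the Dynkin
diagram compatibly with the Galois action, hence cyclically. The cyclic
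permutations are realized by the shifts of the summands in
\eqref{eq:split}, which are semilinear isotopies. Therefore $f$ exists
over $F_s$ and is unique up to $(L\otimes F_s)^\times$. Hilbert's
Theorem~90 allows us to choose it over $F$.
\end{proof}

Springer's construction \cite[\S38.A]{BoI} makes $J(\Gamma)=L\oplus V$ an
Albert algebra, with trace $\Tr_{L/F}(\ell)$ and with norm and adjoint
\begin{equation}\label{eq:albert}
\begin{split}
N_J(\ell,x)&=N_{L/F}(\ell)+N(x)-\Tr_{L/F}\bigl(\ell Q(x)\bigr),\\
(\ell,x)^\#&=\bigl(\ell^\#-Q(x),\ x^2-\ell x\bigr).
\end{split}
\end{equation}
(This holds in every characteristic: in the model \eqref{eq:split} these
are the formulas for hermitian $3\times3$ matrices over $C_0$.) The class
of an Albert algebra $J$ in the cohomology of the split group of type
$\mathsf{F}_4$ has a Rost invariant
\[
r(J)=f_3(J)+g_3(J)\in H^3\bigl(F,\mathbb{Q}/\mathbb{Z}(2)\bigr),
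\qquad 2f_3(J)=3g_3(J)=0.
\]
It depends only on the isotopy class of $J$, that is, on the similarity
class of its norm. We have $g_3(J)=0$ if and only if $J$ is reduced, that
is, not a division algebra. In that case $f_3(J)$ is the class $[n]$ of
the norm $n$ of the coordinate Cayley algebra, and $[n]$ determines $n$.
See \cite[\S40]{BoI}, \cite{GMS} and \cite[\S13]{Pet}.

We write $r(\Gamma)$, $f_3(\Gamma)$, $g_3(\Gamma)$ for the invariants of
$J(\Gamma)$. They are preserved by semilinear isotopies, because
$(\ell,x)\mapsto(\mu\nu(\ell),f(x))$ is a similarity of the norms. The
algebra $J(\Gamma)_L$ is reduced and has $(V,Q)$ as a Peirce component,
so $Q$ is similar to the Pfister form with class $f_3(\Gamma)_L$. As
$[L:F]$ is odd, it follows that $f_3(\Gamma)=0$ if and only if $Q$ is
isotropic, and that
\begin{equation}\label{eq:f3}
f_3\bigl(\Sigma\otimes(L,\rho)\bigr)=[n]
\qquad\text{for $\Sigma=(S,n,\star)$.}
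\end{equation}

The next lemma is essentially due to Springer \cite[Ch.~4 and~6]{SpV}.

\begin{lemma}\label{lem:reduced}
The following are equivalent:
\begin{enumerate}
\item[(i)] $g_3(\Gamma)=0$;
\item[(ii)] $\Gamma$ is isotopic to $\widetilde C\otimes(L,\rho)$ for a
Cayley algebra $C$ over $F$;
\item[(iii)] $\Delta(x)=0$ for some nonzero $x\in V$.
\end{enumerate}
They hold if there is $y\in V$ with $Q(y)=0$ and
$N(y)\in N_{L/F}(L^\times)$.
\end{lemma}

\begin{proof}
(i)$\Rightarrow$(ii). A primitive idempotent $(\ell,x)$ of $J(\Gamma)$ has
trace~$1$ and adjoint~$0$. So $\ell\neq0$, and in $\Gamma^{\ell^{-1}}$ we
have $x^2=x$ and $Q(x)=1$. Over $\Fb$ we can move $(x_1,x_2)$ to $(1,1)$,
and then $x_3=x_1\star x_2=1$. Hence $(\Gamma^{\ell^{-1}},x)$ is a twist
of $(\Gamma_0,1\otimes1)$ by a torsor under $\gAut(C_0)$, which
gives~(ii).

(ii)$\Rightarrow$(iii). We have $\Delta(1\otimes1)=0$.

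(iii)$\Rightarrow$(i). The space $W=Lx+Lx^2$ contains a vector $w\neq0$
with $w^2\in Lw$. Indeed, if $\dim W=1$, take $w=x$. If $\dim W=2$ and
$N(x)=0$, take $w=x^2$ and use \eqref{eq:rank2}. Otherwise the radical of
$b|_W$ is a line $Lw$, and it contains $w^2$ since
$b(w^2,z)=\rho(b(w*z,w))=0$ for $z\in W$. If $w^2=\ell w$, the first
identity in \eqref{eq:rank2} gives $Q(w)=\ell^\#$. Thus $(\ell,w)^\#=0$,
and $J(\Gamma)$ is not a division algebra.

For the last claim, scale $y$ so that $N(y)=1$. By \eqref{eq:rank2}, the
vector $x=y+y^2$ satisfies $x^2=x$ and $Q(x)=1$, whence $\Delta(x)=0$.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $x\in V$ and $x'\in V'$ satisfy $Q(x)=Q'(x')$, $N(x)=N'(x')$ and
$\Delta(x)\neq0$. The stabilizer $H$ of $x$ in $\gAut_L(\Gamma)$ is
simply connected of type $\mathsf{A}_2$, and $\Gamma'$ is the twist of
$\Gamma$ by a class $\eta\in H^1(F,H)$ whose Rost invariant is
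$r(\Gamma')-r(\Gamma)$. If $Q(x)=0$, then $H$ is of inner type.
\end{lemma}

\begin{proof}
We first work over $\Fb$, with both compositions in the form
\eqref{eq:split}. The vectors $x,x^2$ are a basis of a nondegenerate
submodule $W$, and similarly for $x'$. By \eqref{eq:rank2}, the linear
map $W\to W'$ that matches these bases preserves the forms and the
products. A general $y\in W$ has $Q(y)$ invertible and $\Delta(y)\neq0$,
so $y,y^2$ is another basis of $W$. We may therefore replace $x$ by a
suitable multiple of $y$, and $x'$ by its image, and assume $Q(x)=1$.

We can then move $(x_1,x_2)$ and $(x_1',x_2')$ to $(1,1)$. The octonions
$x_3$ and $x'_3$ have norm~$1$ and trace $N(x)$, with $N(x)^2\neq4$. So
they generate quadratic \'etale subalgebras of $C_0$, they are conjugate
under $\gAut(C_0)$, and the stabilizer of $x_3$ is $\gSL_3$; see
\cite[Ch.~1 and~2]{SpV}. This proves that $H$ has the stated type and
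that the isomorphisms $(\Gamma,x)\to(\Gamma',x')$ form an $H$-torsor
$\eta$.

As an $\gSL_3$-module, each $V_i$ is the sum of the standard module, its
dual, and two trivial modules. Hence the representation of $H$ on
$J(\Gamma)$ has Dynkin index~$6$, as does that of $\gAut(J(\Gamma))$. The
inclusion $H\subset\gAut(J(\Gamma))$ thus has Rost multiplier~$1$. The
value of the Rost invariant of $\eta$ follows from the compatibility of
this invariant with homomorphisms and with twisting
(\cite{GMS}, \cite[Lemme~7]{Gille}).

Finally, let $Q(x)=0$. For a nonzero isotropic $c$, the space
$c\star C_0$ has dimension~$4$. So $x*V$ is a $4$-dimensional
$L$-subspace of $V$ stable under $H$. Over $\Fb$, this representation of
$H_L$ contains exactly one of the two $3$-dimensional modules. Therefore
$H_L$ is of inner type, and so is $H$ because $[L:F]$ is odd.
\end{proof}

\section{Classification of cyclic compositions}
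\label{sec:class}

\begin{theorem}\label{th:class}
Two cyclic compositions $\Gamma$, $\Gamma'$ over $(L,\rho)$ are isotopic
if and only if $f_3(\Gamma)=f_3(\Gamma')$ and $g_3(\Gamma)=g_3(\Gamma')$.
\end{theorem}

We have seen that the condition is necessary. The converse rests on three
lemmas, in which we assume that \emph{$F$ has characteristic~$0$ and
$r(\Gamma)=r(\Gamma')$}. The first is a version for cyclic compositions of
the results of \cite{PST} and \cite{Th99}.

\begin{lemma}\label{lem:common}
If there are $x\in V$ and $x'\in V'$ with $Q(x)=Q'(x')$, $N(x)=N'(x')$
and $\Delta(x)\neq0$, then $\Gamma$ and $\Gamma'$ are isomorphic.
\end{lemma}

\begin{proof}
The class $\eta\in H^1(F,H)$ of Lemma~\ref{lem:orbit} has Rost
invariant~$0$, and we must show that it is trivial. If $H=\gSL_1(A)$ with
$\deg A=3$, this is the theorem of Merkurjev and Suslin
\cite[Th.~12.2]{MS} that $(\lambda)\cup[A]=0$ only when $\lambda$ is a
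reduced norm of $A$.

Otherwise $H=\mathbf{SU}(B,\tau)$, where $B$ has degree~$3$ over a
quadratic field extension $M/F$. Choose an extension $F_1/F$ of odd degree
such that $B\otimes_FF_1$ is split. Over $F_1$, the involution is adjoint
to a hermitian form $h$ of rank~$3$, which we scale to have
determinant~$1$, and $\eta$ gives a second form $h'$ of determinant~$1$.
The Rost invariant of $\eta_{F_1}$ is the difference of the classes of
the trace forms of $\langle1\rangle\perp h'$ and
$\langle1\rangle\perp h$ \cite[\S31.B]{BoI}. These are $3$-fold Pfister
forms, so they are isometric, and $h\cong h'$. By the odd degree descent
theorem of Bayer-Fluckiger and Lenstra \cite{BL}, the image of $\eta$ in
$H^1(F,\mathbf{U}(B,\tau))$ is trivial.

Thus $\eta$ is the coboundary of an element $\lambda\in M^\times$ with
$\lambda\tau(\lambda)=1$, and it is trivial if $\lambda$ is the reduced
norm of a unitary element. By \cite[Prop.~6.1]{Mer}, the reduced norms of
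unitary elements are the quotients $z/\tau(z)$ with
$z\in\Nrd(B^\times)$. The first case, applied over $M$, shows that
$\lambda\in\Nrd(B^\times)$. Hence $\lambda^2=\lambda/\tau(\lambda)$ is
the reduced norm of a unitary element. So is
$\lambda^3=\Nrd(\lambda)$, and therefore so is~$\lambda$.
\end{proof}

The analogue of the second lemma for Albert algebras is due to Rost
\cite{Rost}. We give a different proof, based on the following result of
Garibaldi, Petrov and Semenov \cite[Lemma~10.2]{GPS}:
\begin{quote}
Let $E$ be a group of inner type $\mathsf{E}_6$ with Tits algebra $A$.
Then $E$ is isotropic over the function field of the Severi--Brauer
variety of $A$ if and only if the variety $X_2$ of parabolic subgroups of
type~$2$ has a zero-cycle of degree prime to~$3$.
\end{quote}
The variety $X_2$ is the closed orbit in the projective space of
$\Lie E$. Its points are the lines spanned by root elements.

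\begin{lemma}\label{lem:prime3}
If $g_3(\Gamma)\neq0$, then $\Gamma$ and $\Gamma'$ become isomorphic over
a finite extension of $F$ of degree prime to~$3$.
\end{lemma}

\begin{proof}
We may replace $F$ by the fixed field of a Sylow $3$-subgroup of its
absolute Galois group; $L$ remains a field and $g_3$ remains nonzero. Now
$L$ has no quadratic extension, so there is $x'\neq0$ in $V'$ with
$Q'(x')=0$. Put $a=N'(x')$. Then $a\neq0$ by Lemma~\ref{lem:reduced}. In
view of Lemma~\ref{lem:common}, it is enough to find $x\in V$ with
$Q(x)=0$ and $N(x)=a$.

Let $E$ be the group of linear transformations of $J=J(\Gamma)$ that
preserve the norm. It is simply connected of inner type $\mathsf{E}_6$,
and it is isotropic over every field that reduces $J$. By
\eqref{eq:albert}, the torus $T$ of elements of norm~$1$ in $L$ embeds in
$E$ by
\[
s\cdot(\ell,x)=(s^{-2}\ell,sx),
\]
and $\gmu_3\subset T$ is the center of $E$. The map
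$\psi(s)=\rho^2(s)/\rho(s)$ induces an isomorphism $T/\gmu_3\to T$.
Choose $\alpha\in\Fb$ with $\alpha^3=a$, and define a cocycle
$(c_\sigma)$ with values in $T/\gmu_3\subset E^{\ad}$ by
\[
\psi(c_\sigma)=\sigma(\alpha)/\alpha
\qquad\text{for $\sigma\in\Gal(\Fb/F)$.}
\]
Its class corresponds under $\psi$ to the class of $a$ in
$H^1(F,T)=F^\times/N_{L/F}(L^\times)$. Let $E'$ be the twist of $E$ by
this cocycle.

The Tits algebra $A$ of $E'$ represents the image of $(c_\sigma)$ under
the connecting map $H^1(F,T/\gmu_3)\to H^2(F,\gmu_3)$. This map is
injective over every extension of $F$, by Hilbert's Theorem~90, since
$T/\gmu_3=(R_{L/F}\Gm)/\Gm$. So the cocycle becomes trivial over the
function field $F_1$ of the Severi--Brauer variety of $A$. Consequently
$E'_{F_1}\cong E_{F_1}$, and $a$ is a norm from the field
$L\otimes F_1$. By Lemma~\ref{lem:reduced}, the class
$g_3(\Gamma')=g_3(\Gamma)$ vanishes over $F_1$. Hence $E'_{F_1}$ is
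isotropic. The result quoted above gives a zero-cycle of degree prime
to~$3$ on the variety $X_2$ of $E'$. All finite extensions of $F$ have
$3$-power degree, so $X_2$ has a rational point. In other words, there is
a root element in
\begin{equation}\label{eq:twist}
\Lie E'=\{\xi\in(\Lie E)\otimes\Fb\mid
c_\sigma\,\sigma(\xi)\,c_\sigma^{-1}=\xi\text{ for all }\sigma\}.
\end{equation}

We extract $x$ from such an element. Work over $\Fb$ in the model
\eqref{eq:split}, and write $\times$ for the polarization of the adjoint.
Since $E$ preserves the cone $u^\#=0$, every
$\xi\in(\Lie E)\otimes\Fb$ satisfies $e_i\times\xi(e_i)=0$. By
\eqref{eq:albert} this means
\[
\xi(e_i)=h_ie_i+y_{i+1}+z_{i+2}\qquad\text{with $h_i\in\Fb$ and
$y_j,z_j\in V_j$.}
\]
Put $h(\xi)=(h_1,h_2,h_3)\in L\otimes\Fb$ and
$y(\xi)=(y_1,y_2,y_3)\in V\otimes\Fb$. These linear maps commute with the
Galois action, which permutes the indices cyclically. For $s\in T(\Fb)$
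we have $s\xi s^{-1}(e_i)=s_i^2\,s\cdot\xi(e_i)$ and
$s_i^2s_{i+1}=s_i/s_{i+2}=\psi(s)_{i+1}$, whence
\begin{equation}\label{eq:equiv}
h(s\xi s^{-1})=h(\xi),\qquad y(s\xi s^{-1})=\psi(s)\,y(\xi).
\end{equation}

Suppose $\xi$ is a root element. The corresponding coroot has weights
$0,\pm1$ on $J$ and on its dual, and the image of $\xi$ is the space of
weight~$1$. Since $\times$ is an $E$-equivariant map from $J\otimes J$ to
the dual of $J$, it vanishes on this image. The $e_{i+1}$-component of
$\xi(e_i)^\#=0$ gives $n(y_{i+1})=0$. The $V_1$-component of
$\xi(e_1)\times\xi(e_2)=0$ and the $e_1$-component of
$\xi(e_2)\times\xi(e_3)=0$ give
\[
y_2\star y_3=h_1z_1\qquad\text{and}\qquad b_n(z_1,y_1)=h_2h_3.
\]
Therefore
\begin{equation}\label{eq:root}
Q\bigl(y(\xi)\bigr)=0\qquad\text{and}\qquad
N\bigl(y(\xi)\bigr)=b_n(y_2\star y_3,y_1)=h_1h_2h_3.
\end{equation}

The $E'(F)$-conjugates of a root element of $\Lie E'$ span $\Lie E'$,
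because $E'(F)$ is Zariski dense and the adjoint representation is
irreducible. Since $h$ is nonzero on $\Lie T$, there is a root element
$\xi\in\Lie E'$ with $h(\xi)\neq0$. By \eqref{eq:twist} and
\eqref{eq:equiv}, both $h(\xi)$ and $\alpha y(\xi)$ are Galois invariant.
So $h(\xi)\in L^\times$, and $x=\alpha\,h(\xi)^{-1}y(\xi)$ lies in $V$.
By \eqref{eq:root} we have $Q(x)=0$ and $N(x)=\alpha^3=a$.
\end{proof}

The third lemma removes the extension. By Lemma~\ref{lem:common}, a
single common zero of the forms $Q-Q'$ and $N-N'$ yields a subspace of
zeros of half the dimension. This lets us interpolate with polynomials of
half the degree that Springer's argument requires.

\begin{lemma}\label{lem:descent}
If $g_3(\Gamma)\neq0$ and $Q\cong Q'$, then $\Gamma$ and $\Gamma'$ are
isomorphic.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:prime3} there is an isomorphism
$\phi\colon\Gamma_K\to\Gamma'_K$ over an extension $K/F$ of degree $m$
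prime to~$3$. Choose $m$ minimal, and suppose $m>1$. On $U=V\oplus V'$
consider the forms
\[
q(x,x')=Q(x)-Q'(x')\in L,\qquad c(x,x')=N(x)-N'(x')\in F.
\]
We claim:
\begin{itemize}
\item[$(*)$] if $[K_1:F]$ is prime to~$3$ and smaller than $m$, then $q$
and $c$ have no common zero $u\neq0$ in $U\otimes_FK_1$.
\end{itemize}
Indeed, $L\otimes K_1$ is a field and $g_3$ stays nonzero over $K_1$. For
a common zero $(x,x')\neq0$ we have $\Delta(x)=\Delta'(x')$, and this is
nonzero by Lemma~\ref{lem:reduced}. Lemma~\ref{lem:common} then gives
$\Gamma_{K_1}\cong\Gamma'_{K_1}$, against the choice of $m$.

Write $K=F(\theta)$, and let $p\in F[X]$ be the minimal polynomial of
$\theta$. The graph $\Lambda$ of $\phi$ is an $L\otimes K$-subspace of
$U\otimes_FK$, of codimension $8m$ over $L$, on which $q$ and $c$ vanish.
We show that there is a nonzero $u\in U\otimes_FF[X]$ such that
\begin{equation}\label{eq:u}
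\deg u\le m/2,\qquad u(\theta)\in\Lambda,\qquad q(u)=0\text{ in }L[X].
\end{equation}
The polynomials of degree at most $d=\lfloor m/2\rfloor$ form an
$L$-vector space of dimension $16(d+1)$. If $m$ is odd, this dimension is
$8m+8$, so some $u\neq0$ has $u(\theta)\in\Lambda$, and
$\deg q(u)\le m-1$. If $m$ is even, the dimension is $8m+16$. As $q$ is
hyperbolic, we may impose $8$ further linear conditions to put the
coefficient of $X^d$ in a fixed maximal totally isotropic subspace of
$U$. Again some $u\neq0$ has $u(\theta)\in\Lambda$ and
$\deg q(u)\le m-1$. In both cases $p$ divides $q(u)$ in $L[X]$, so
$q(u)=0$.

Choose $u\neq0$ satisfying \eqref{eq:u} with minimal degree $e$. Its
leading coefficient is a zero of $q$, hence not of $c$, by $(*)$ with
$K_1=F$. Thus $c(u)\in F[X]$ has degree exactly $3e$. It is divisible by
$p$, and the quotient has degree $3e-m$, which is prime to~$3$ and at
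most $m/2$. So $c(u)$ has an irreducible factor $p_1$ whose degree is
prime to~$3$ and at most $m/2$. The image of $u$ over $K_1=F[X]/(p_1)$ is
a common zero of $q$ and $c$, so $u=p_1u_1$ by $(*)$. Since
$p_1(\theta)\neq0$, the polynomial $u_1$ satisfies \eqref{eq:u}. This
contradicts the choice of $e$. Hence $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:class}]
Let $r(\Gamma)=r(\Gamma')$, and suppose first that $F$ has
characteristic~$0$. If $g_3(\Gamma)=0$, then by Lemma~\ref{lem:reduced}
both compositions are isotopic to ones induced by para-Cayley
compositions. By \eqref{eq:f3} the two Cayley algebras have the same
norm, so they are isomorphic.

Let $g_3(\Gamma)\neq0$. If $\lambda=Q(x)\neq0$, the form $\lambda^\#Q$
takes the value $(\lambda^\#)^2$ at $x^2$. Replacing $\Gamma$ by
$\Gamma^\lambda$, and likewise for $\Gamma'$, we may assume that $Q$ and
$Q'$ represent~$1$. They are then Pfister forms with the same class, hence
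isometric, and Lemma~\ref{lem:descent} applies.

In positive characteristic we use the lifting method of \cite{Gille}. Let
$O$ be a complete discrete valuation ring with residue field $F$ and
fraction field $K$ of characteristic~$0$. The pair $(L,\rho)$ lifts to an
unramified extension of $O$, so $\Gamma_0$ lifts to $O$, and the
automorphism group of the lift is a semisimple group scheme
$\mathcal{G}$. As $\mathcal{G}$ is smooth, the classes of $\Gamma$ and
$\Gamma'$ lift to $\gamma,\gamma'\in H^1(O,\mathcal{G})$. Through
\eqref{eq:albert}, these define lifts of $J(\Gamma)$ and $J(\Gamma')$. By
\cite[Th.~2]{Gille}, for a torsor over $O$ under a split simply connected
simple group, here of type $\mathsf{F}_4$, the Rost invariant of the
closed fiber determines that of the generic fiber. So the cyclic
compositions $\gamma_K$ and $\gamma'_K$ have the same invariants, and
they are isotopic. By Lemma~\ref{lem:isot}(i), they have the same image
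in $H^1(K,\mathcal{G}^{\ad})$. The map
$H^1(O,\mathcal{G}^{\ad})\to H^1(K,\mathcal{G}^{\ad})$ is injective by
Nisnevich's theorem on reductive groups over discrete valuation rings
(see \cite{Guo}). Reducing to $F$ and using Lemma~\ref{lem:isot}(i)
again, we find that $\Gamma$ and $\Gamma'$ are isotopic.
\end{proof}

\begin{corollary}\label{cor:albert}
Over a field of characteristic different from $2$ and $3$, two Albert
algebras are isotopic if and only if they have the same invariants $f_3$
and $g_3$. Two first Tits constructions are isomorphic if and only if
they have the same invariant~$g_3$.
\end{corollary}

\begin{proof}
Let $r(J)=r(J')$. If $g_3(J)=0$, both algebras are reduced with the same
coordinate algebra, so they are isotopic. Otherwise they are division
algebras. By Thakur's theorem \cite{Th21}, some isotope of $J$ contains a
cyclic cubic field $L$. Then $g_3(J')_L=g_3(J)_L=0$, so $L$ reduces $J'$.
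By \cite{PRcubic}, a cubic field that reduces an Albert algebra embeds in
one of its isotopes. An Albert algebra containing $L$ has the form
$J(\Gamma)$ for a cyclic composition $\Gamma$ over $(L,\rho)$
\cite[Ch.~6]{SpV}, so Theorem~\ref{th:class} shows that $J$ and $J'$ are
isotopic. A first Tits construction has $f_3=0$ and is isomorphic to all
its isotopes \cite[Cor.~4.9]{PRspringer}, which gives the second
statement.
\end{proof}

\section{Trialitarian automorphisms of groups of type $^3\D$}
\label{sec:groups}

Let $G$ be adjoint or simply connected of type $^3\D$, with cubic field
$L$, and let $\rho$ be either generator of $\Gal(L/F)$. A simply connected
group and its adjoint quotient have the same automorphisms, so in the
proofs we take $G$ simply connected, with center $Z$. It is an inner form
of $G_0$, and its Tits class $t_G\in H^2(F,Z)$ is the obstruction to
lifting its class from $H^1(F,G_0^{\ad})$ to $H^1(F,G_0)$. Thus $t_G=0$
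if and only if $G\cong\gAut_L(\Gamma)$ for some $\Gamma$; equivalently,
the Allen invariant of $G$ is split. In that case we put
\[
f_3(G)=f_3(\Gamma),\qquad g_3(G)=g_3(\Gamma),\qquad r(G)=r(\Gamma).
\]
By Lemma~\ref{lem:isot}(ii), these classes do not depend on $\Gamma$. Nor
do they depend on $\rho$, since replacing $\rho$ by $\rho^2$ and $*$ by
the opposite product does not change $J(\Gamma)$. Theorem~\ref{th:class}
now reads as follows.

\begin{theorem}\label{th:groups}
Two simply connected (or two adjoint) groups of type $^3\D$ over $F$ with
trivial Tits class are isomorphic if and only if they have isomorphic
cubic fields and the same invariant $r$.\qed
\end{theorem}

We come to the main result. Its first part is known (\cite{Gar},
\cite[\S4]{KT}). In the second, the passage between automorphisms and
symmetric compositions follows the argument of \cite[\S3]{KT}.

\begin{theorem}\label{th:main}
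Let $G$ be an adjoint or simply connected group of type $^3\D$ over an
arbitrary field $F$.
\begin{enumerate}
\item[(i)] If $t_G\neq0$, then $G$ has no outer automorphism over $F$.
\item[(ii)] If $t_G=0$, the conjugacy classes in $\Aut(G)$ of
trialitarian automorphisms $\varphi$ with $\pi(\varphi)=\rho$ are in
bijection with the isomorphism classes of symmetric compositions
$\Sigma=(S,n,\star)$ over $F$ such that
\begin{equation}\label{eq:main}
[n]=f_3(G)\qquad\text{and}\qquad
g_3\bigl(\Sigma\otimes(L,\rho)\bigr)=g_3(G).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
(i) An outer automorphism $\varphi$ fixes $t_G$, and
$1+\varphi+\varphi^2$ is zero on $Z$. So $3t_G=0$, while $2t_G=0$ because
$Z$ has exponent~$2$.

(ii) Let $G=\gAut_L(\Gamma)$. By Theorem~\ref{th:class} and
\eqref{eq:f3}, condition \eqref{eq:main} holds if and only if there is an
$L$-linear isotopy $f\colon\Sigma\otimes(L,\rho)\to\Gamma$. We then
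attach to $\Sigma$ the trialitarian automorphism
$\Int(f\widehat\rho f^{-1})$. Its conjugacy class does not depend on $f$.

To see that every class is obtained, use Lemma~\ref{lem:isot}(ii) to
write $\varphi=\Int(t)$ with $t$ a $\rho$-semilinear isotopy. Then $t^3$
is a scalar $\lambda\in L^\times$, and $\lambda\in F^\times$ because it
commutes with $t$. So $V$ is a module over the cyclic algebra
$(L,\rho,\lambda)$. As $9$ does not divide $\dim_FV=24$, this algebra is
split. Hence $\lambda$ is a norm from $L$, and after scaling we have
$t^3=\Id$. The multiplier $\mu$ of $t$ then has norm~$1$, so
$\mu=\rho(\zeta)/\zeta$ for some $\zeta\in L^\times$. As an isotopy of
$\Gamma^\zeta$, the map $t$ has multiplier~$1$. By Galois descent its
fixed points form a symmetric composition $\Sigma$ with
$\Gamma^\zeta=\Sigma\otimes(L,\rho)$ and $t=\widehat\rho$.

Suppose that $\Sigma$ and $\Sigma'$ give conjugate automorphisms. We may
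take the conjugating automorphism to be inner, after multiplying it by a
power of one of them. By Lemma~\ref{lem:isot}(ii), there is an $L$-linear
isotopy $g\colon\Sigma\otimes(L,\rho)\to\Sigma'\otimes(L,\rho)$ with
$g\widehat\rho g^{-1}=\lambda\widehat\rho$ for some
$\lambda\in L^\times$. Taking cubes gives $N_{L/F}(\lambda)=1$, so
$\lambda=\rho(\zeta)/\zeta$ for some $\zeta$, and $\zeta g$ commutes with
$\widehat\rho$. Thus $\zeta g$ maps $S$ to $S'$, its multiplier $\mu$
lies in $F^\times$, and $\mu^{-1}\zeta g$ restricts to an isomorphism
$\Sigma\to\Sigma'$.
\end{proof}

We say that a trialitarian automorphism is of \emph{para-Cayley type} or
of \emph{Okubo type} according to the type of $\Sigma$.

\begin{corollary}\label{cor:exist}
Suppose $t_G=0$.
\begin{enumerate}
\item[(i)] The group $G$ has trialitarian automorphisms of para-Cayley
type if and only if $g_3(G)=0$. Those above $\rho$ then form one
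conjugacy class.
\item[(ii)] If $f_3(G)=0$, then $G$ has a trialitarian automorphism of
Okubo type. If it has one, then $f_3(G)$ vanishes over $F(\omega)$.
\item[(iii)] If $\omega\in F$, in particular in characteristic~$3$, then
$G$ has a trialitarian automorphism if and only if $f_3(G)=0$ or
$g_3(G)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:reduced} and Theorem~\ref{th:main},
since a Cayley algebra is determined by its norm. The second assertion of
(ii) holds because the norm of an Okubo composition is hyperbolic over
$F(\omega)$, and (iii) follows from (i) and (ii).

It remains to treat $G=\gAut_L(\Gamma)$ with $f_3(\Gamma)=0$. For every
$a\in F^\times$ there is an Okubo composition $\Sigma_a$ containing an
element $x_a$ with $n(x_a)=0$ and $b_n(x_a\star x_a,x_a)=a$, namely the
algebra $\mathcal{O}_{a,1}$ of \cite{El23}. If $g_3(\Gamma)=0$, then
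$\Sigma_1$ satisfies \eqref{eq:main}, by the last claim of
Lemma~\ref{lem:reduced}.

Let $g_3(\Gamma)\neq0$. Take $x\neq0$ in $V$ with $Q(x)=0$; then
$a=N(x)\neq0$ by Lemma~\ref{lem:reduced}. By Lemma~\ref{lem:orbit},
$\Gamma$ is the twist of $\Sigma_a\otimes(L,\rho)$ by a class in
$H^1(F,H)$, where the stabilizer $H$ of $x_a$ is $\gSL_1(A)$ for some $A$
of degree~$3$. Since $H^1(F,H)=F^\times/\Nrd(A^\times)$, this class comes
from the flat cohomology of the center $\gmu_3$ of $H$. The map
$\widehat\rho$ fixes $x_a$, so it normalizes $H$. It centralizes
$\gmu_3$, which has no automorphism of order~$3$. Hence $\gmu_3$ lies in
the centralizer of $\widehat\rho$, which is $\gAut(\Sigma_a)$. Therefore
$\Gamma\cong\Sigma\otimes(L,\rho)$ for a twisted form $\Sigma$ of
$\Sigma_a$, and $\Sigma$ is an Okubo composition.
\end{proof}

The last argument is parallel to the description of first Tits
constructions by isotropic Springer forms in \cite{PRspringer} and
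\cite[\S4]{PT}.

Suppose now that the characteristic is not $2$ or $3$ and that
$\omega\in F$. Write $L=F(\gamma)$ with $\gamma^3=c\in F^\times$ and
$\rho(\gamma)=\omega\gamma$. The Okubo compositions $\Sigma(A)$ are
classified by the central simple $F$-algebras $A$ of degree~$3$
\cite[\S34]{BoI}, and
\begin{equation}\label{eq:cup}
g_3\bigl(\Sigma(A)\otimes(L,\rho)\bigr)=[A]\cup(c)
\end{equation}
by \cite[Remark~2.1]{KT}. (A different sign convention exchanges $A$ and
its opposite.) Theorem~\ref{th:main} then takes the following form.

\begin{corollary}\label{cor:explicit}
Under these assumptions, let $t_G=0$. If $f_3(G)\neq0$, then $G$ has no
trialitarian automorphism of Okubo type. If $f_3(G)=0$, the conjugacy
classes of those above $\rho$ are in bijection with the isomorphism
classes of central simple $F$-algebras $A$ of degree~$3$ such that
$[A]\cup(c)=g_3(G)$.\qed
\end{corollary}

Restriction to $F(\omega)$ is injective on $3$-torsion, so \eqref{eq:cup}
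makes condition \eqref{eq:main} explicit over every field of
characteristic different from $2$ and $3$. We end by showing that, when
$\omega\notin F$, neither implication in Corollary~\ref{cor:exist}(ii)
can be reversed.

\begin{examples}
Let a smooth group $H\subset\mathbf{GL}_m$ act by automorphisms on a
cyclic composition over a field $k_0$. Its \emph{generic twist} is the
twist by the generic fiber of $\mathbf{GL}_m\to\mathbf{GL}_m/H$. Every
$H$-torsor over an extension of $k_0$ is a fiber of this map. The
conditions $f_3=0$ and $g_3=0$ say that $Q$, respectively $\Delta$, has a
nontrivial zero, and such zeros specialize to every point of a smooth
base. So if one of the invariants is nonzero for some twist, it is nonzero
for the generic twist.
\smallbreak\noindent
(i) Take $k_0=\mathbb{Q}$, any cyclic cubic field, the cyclic composition
induced by an Okubo composition $\Sigma$, and $H=\gAut(\Sigma)$. An Okubo
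composition with definite norm gives a twist with $f_3\neq0$. By
\eqref{eq:cup}, the symbol algebra $(s,t)$ over $\mathbb{Q}(\omega)(s,t)$
gives one with $g_3\neq0$. The generic twist is induced, so its
automorphism group has a trialitarian automorphism although $f_3\neq0$
and $g_3\neq0$.
\smallbreak\noindent
(ii) Take $k_0=\mathbb{F}_3$, the cubic field $\mathbb{F}_{27}$, the
composition $\Gamma_0$, and $H=G_0$. A Cayley division algebra over a
rational function field gives a twist with $f_3\neq0$. The first Tits
construction on the cyclic algebra $(\mathbb{F}_{27}(s,t),\rho,s)$ and
the scalar $t$ gives one with $g_3\neq0$. So the generic twist
$\overline\Gamma$, defined over a field $k$ of characteristic~$3$, has
both invariants nonzero. The class $f_3(\overline\Gamma)$ is that of a
Pfister form over $k$ \cite[\S40]{BoI}, so it vanishes over some quadratic
extension $k(\sqrt{\overline u})$.

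Let $u$ be a lift of $\overline u$ to a Cohen ring of $k$, and let $F$ be
obtained by adjoining $\sqrt{-3u}$ to the fraction field of this ring.
The valuation ring $O$ of $F$ has residue field $k$, and
$F(\omega)=F(\sqrt u)$. Lift $\overline\Gamma$ to $O$, with underlying
module $\mathcal{V}$ and generic fiber $\Gamma$. By Hensel's lemma $Q$ is
isotropic over $L(\omega)$, so $f_3(\Gamma)$ vanishes over $F(\omega)$.

Yet $\gAut_L(\Gamma)$ has no trialitarian automorphism. Otherwise, as in
the proof of Theorem~\ref{th:main}, there is a $\rho$-semilinear isotopy
$t$ with $t^3=\Id$. Its multiplier has norm~$1$, so it is a unit and $t$
preserves $\Delta$. By Lemma~\ref{lem:reduced} the reduction of $\Delta$
has no nontrivial zero, hence
$\mathcal{V}=\{x\in V\mid\Delta(x)\in O\}$. Thus $t$ preserves
$\mathcal{V}$ and induces a $\rho$-semilinear isotopy of order~$3$ of
$\overline\Gamma$. This contradicts Corollary~\ref{cor:exist}(iii)
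over~$k$.
\end{examples}

\end{document}
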